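\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lemm}[thrm]{Lemma}
\newtheorem{coro}[thrm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}

\newcommand{\kk}{{\bf k}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\KK}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Psh}{\operatorname{Psh}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\colim}{\operatorname*{colim}}

\begin{document}

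\title{Uniqueness of String Operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a simply connected closed manifold whose loop space homology grows
polynomially, we show that the chain level BV structure of string topology
extends to an action of the moduli spaces of Riemann surfaces of all genera,
and that the extension is unique up to one scalar. This holds over every field.
It follows from a classification of the field theories on a factorizable framed
$E_2$-algebra, which also applies to classifying spaces and to matrix
factorizations.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

The Hochschild cochains of an associative algebra carry a product and a bracket
\cite{G}, which come from an action of the little discs operad $E_2$. Chas and
Sullivan \cite{CS} found the same operations, together with a BV operator, on the
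homology of the free loop space $LM$ of a closed oriented manifold. The algebraic
explanation is that Poincar\'e duality promotes the Hochschild complex to an
algebra over the framed little discs; see \cite{TZ1}, \cite{BR}. Framed little
discs are the surfaces of genus zero with one output. Tradler and Zeinalian
\cite{TZ2} constructed operations labelled by ribbon graphs of every genus, and
asked how these relate to moduli spaces of Riemann surfaces and to the topology
of $LM$. Operations parametrized by moduli spaces have since been obtained
algebraically \cite{C}, \cite{KS}, \cite{WW}, \cite{KTV}, geometrically
\cite{Go}, \cite{CM}, and from the cobordism hypothesis \cite{L1}.

These constructions leave open how many such structures the closed string
complex has. Do the operations of higher genus contain information that is not
present in genus zero? Must two constructions that agree in genus zero agree
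altogether? There is no formal reason for this. The obstruction theory for
raising the genus involves the unstable cohomology of all moduli spaces
\cite{St}, and one can alter a cohomological field theory in positive genus
without altering it in genus zero \cite{PZ}. Teleman \cite{Te} classified the
field theories whose algebra is semisimple. His proof inverts the operation of
adding a handle, and in string topology that operation is zero \cite{Ta}.

We answer both questions for elliptic manifolds. Let $\kk$ be a field, and let
$M$ be a closed simply connected manifold of dimension $d$ such that
$H_\bullet(\Omega M;\kk)$ grows at most polynomially. Spheres, and more generally
all simply connected homogeneous spaces of compact Lie groups, are examples. Fix
any framed $E_2$-structure on $C_\bullet(LM)[-d]$ which refines the Hochschild
$E_2$-structure. Theorem \ref{manifold-theorem} says that the space of all its
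extensions to a field theory of dimension $d$ is homotopy equivalent to the
discrete set $\kk$. The scalar only rescales the operations. Thus, up to this
scalar, the coproduct, the operations of every genus, and all homotopies between
them are determined by the operations of genus zero with one output. Existence
is part of the statement, so we also obtain a construction of the higher
operations which uses neither graphs nor open strings. Theorem \ref{BG-theorem}
is the same result for the classifying space of any connected compact Lie group,
and of any finite $p$-group in characteristic $p$. Corollary \ref{MF-corollary}
says that Teleman's formula $\exp(\sum s_j\kappa_j)$ describes all the freedom in
the field theory of an arbitrary isolated hypersurface singularity.

The property which replaces semisimplicity is a nondegeneracy of the bracket. An
$E_2$-algebra $V$ maps to its own Hochschild complex in two ways, and $V$ is
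called factorizable if, roughly, the product $V\otimes V\to CH^\bullet(V,V)$ of
these maps is an equivalence. In any field theory one may insert elements of $V$
at arbitrary points of a surface, so each operation refines to a map out of
factorization homology. For the algebras above we show that these refined maps
form a one-dimensional complex, for every surface. The cohomology of moduli
spaces then drops out of the problem.

Factorizability of $E_2$-algebras, modelled on modular tensor categories, appears
in the work of Brochier, Jordan, Safronov and Snyder \cite{BJSS}. The closest
precedent for our argument is the classification of modular functors by Brochier
and Woike \cite{BW}. They also use module maps out of factorization homology, and
they build from them a universal extension of the surface operad. Their theories
take values in a $(2,1)$-category and start from a self-dual algebra. Here the
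target is not truncated, the algebra need not be dualizable, and no coproduct is
given in advance. Regarding a field theory as a boundary condition for
factorization homology is in the spirit of \cite{JS}.

The results have two limitations. We prove nothing for manifolds that are not
elliptic. Also, we do not compute the scalar for the individual constructions
cited above, some of which are only defined on homology; but see Corollary
\ref{euler-corollary}.

The paper is arranged as follows. Section \ref{surface-section} defines field
theories and treats the ground field. Section \ref{algebra-section} introduces
factorizable algebras and gives a criterion for a Hochschild complex to be one.
In section \ref{action-section} we construct a symmetric monoidal category $\E_V$
whose sections are the field theories on $V$, and prove the classification. These
two sections contain the main argument. Section \ref{variations-section} applies
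it to singularities, classifying spaces, and manifolds.

\section{Actions of surfaces}\label{surface-section}

Categories are $\infty$-categories, and all tensor products, homomorphisms and
colimits are derived. Complexes are graded homologically, and $[1]$ raises degrees
by one. We write $\C$ for the category of modules over a commutative differential
graded algebra $K$. In the applications, $K$ is a field $\kk$ or the ring
$\kk[t,t^{-1}]$.

\subsection{Field theories}\label{theory-section}

Let $\B$ be the symmetric monoidal category whose objects are closed oriented
$1$-manifolds, and whose morphisms are the oriented bordisms in which every
component has an outgoing circle. Its mapping spaces are disjoint unions of the
spaces $B\Diff_\partial(\Sigma)$, that is, of moduli spaces of Riemann surfaces
with parametrized boundary. Three bordisms will be used throughout,
$$ D:\emptyset\to S^1,\qquad P:S^1\sqcup S^1\to S^1,\qquad
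A:\emptyset\to S^1\sqcup S^1, $$
namely the disc, the pair of pants, and the annulus. Every morphism of $\B$ is
obtained from these and from cylinders by disjoint union and composition.

For a bordism $\Sigma$ with $p$ inputs and $q$ outputs, put
$$ \gamma(\Sigma)=\tfrac12\big(q-p-\chi(\Sigma)\big). $$
This integer is additive under composition and disjoint union. It equals $g+q-1$
when $\Sigma$ is connected of genus $g$. The bordisms with $\gamma=0$ form a
subcategory $\D\subset\B$. By filling in the circles, we identify $\D$ with the
category of finite disjoint unions of oriented discs and their embeddings. A
\emph{framed $E_2$-algebra} $V$ is a symmetric monoidal functor $\D\to\C$. We also
write $V$ for its value on one disc.

String operations shift degrees, and we record this as follows. Let $\B_\ZZ$ have
objects $(C,m)$ with $C\in\B$ and $m\in\ZZ$, the morphisms $(C,m)\to(C',m')$ being
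the bordisms with $\gamma=m'-m$. It contains $\D_\ZZ=\D\times\ZZ$. Given $V$ and an
integer $d$, we have a symmetric monoidal functor,
\begin{equation}\label{V-d}
\D_\ZZ\to\C,\qquad (C,m)\mapsto V(C)[2dm].
\end{equation}

\begin{defn}\label{theory}
A \emph{field theory of dimension $d$ on $V$} is a symmetric monoidal functor
$Z:\B_\ZZ\to\C$, with a monoidal identification of its restriction to $\D_\ZZ$ with
\eqref{V-d}. The space of these is denoted by $\T_d(V)$.
\end{defn}

Such a theory consists of operations,
$$ C_\bullet\big(B\Diff_\partial(\Sigma)\big)\otimes V^{\otimes p}\to
V^{\otimes q}[2d\gamma(\Sigma)], $$
which are coherently compatible with gluing, and which are prescribed when
$\gamma(\Sigma)=0$. For $V=C_\bullet(LM)[-d]$, this is the usual shift by
$d\chi(\Sigma)$ on the unshifted chains. Since $\B$ is the quotient of $\B_\ZZ$ by
$\ZZ$, the space $\T_0(V)$ is simply the space of extensions of $V$ from $\D$ to
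$\B$. The tensor product of functors gives an action,
$$ \T_0(K)\times\T_d(V)\to\T_d(V). $$

\subsection{The case of strict algebras}\label{strict-section}

Let $K=\kk$ be a field. The simplest algebra is $\kk$ itself.

\begin{prop}\label{scalars}
The space $\T_0(\kk)$ is equivalent to the set $\kk$. The theory labelled by
$\lambda$ assigns to $\Sigma$ the scalar $\lambda^{\gamma(\Sigma)}$, where $0^0=1$.
\end{prop}
\begin{proof}
The space of endomorphisms of $\kk$ is discrete. A theory is therefore a
$\kk$-valued function on diffeomorphism classes of bordisms, which is multiplicative
under composition and disjoint union, and equals $1$ on $\D$. It is determined by
its value $\lambda$ on $A$, and $\lambda^\gamma$ is such a function.
\end{proof}

We write $\lambda^\gamma Z$ for the product of this theory with $Z$. For other
strict algebras the scalars are not the only freedom. Each Frobenius form on
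$\kk[x]/(x^n)$, for example, gives a different theory on this commutative algebra.
Any uniqueness theorem must therefore make use of the bracket and its higher
homotopies.

\section{Factorizable algebras}\label{algebra-section}

In this section we look at one surface at a time. Families of surfaces and
coherence are postponed to section \ref{action-section}.

\subsection{Local maps}\label{local-section}

Fix a framed $E_2$-algebra $V$ and an integer $d$. Recall from \cite{AF1} that the
factorization homology $\int_XV$ of an oriented surface $X$ is the value, on the
presheaf $\Emb(-,X)$, of the colimit preserving extension $\Psh(\D)\to\C$ of $V$.
Embeddings always preserve orientations and take values in the interior. We put
$$ U_C=\int_{C\times\mathbb R}V,\qquad U=U_{S^1},\qquad V_\Sigma=\int_\Sigma V. $$
Then $U_C$ is an associative algebra, and for $\Sigma:C\to C'$ the complex
$V_\Sigma$ is a $(U_{C'},U_C)$-bimodule. Factorization homology takes disjoint
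unions to tensor products. By excision \cite{AF1}, it takes gluings along collars
to relative tensor products; in particular,
$V_{\Sigma'\circ\Sigma}\simeq V_{\Sigma'}\otimes_{U_{C'}}V_\Sigma$. Let
$D_C:\emptyset\to C$ be the union of discs bounding $C$. We abbreviate $V_{D_C}$ to
$V_C$. It is a left $U_C$-module with underlying complex $V^{\otimes\pi_0C}$.

\begin{defn}\label{local}
Let $\Sigma:C\to C'$ be a bordism, and let $N$ and $N'$ be left modules over $U_C$
and $U_{C'}$. A \emph{local map} from $N$ to $N'$ over $\Sigma$ is a
$U_{C'}$-linear map,
$$ f:V_\Sigma\otimes_{U_C}N\to N'[2d\gamma(\Sigma)]. $$
A local map from $V_C$ to $V_{C'}$ is called \emph{universal} if the adjoint map,
$$ f_n:V_C\otimes V^{\otimes n}\to
\Hom_{U_{C'}}\big(V_\Sigma,\,V_{C'}\otimes V^{\otimes n}\big)[2d\gamma(\Sigma)], $$
is an equivalence for every $n\geq0$. Here $V^{\otimes n}$ is only a complex of
coefficients, on which nothing acts.
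\end{defn}

Local maps can be composed and tensored. When the modules are not named, they are
understood to be $V_C$ and $V_{C'}$. If $\Sigma$ lies in $\D$, then
$\Sigma\circ D_C=D_{C'}$, and excision gives a local map $g_\Sigma$ over $\Sigma$.

\begin{lemm}\label{formal}
Let $f$ be a local map over $\Sigma:C\to C'$.
\begin{enumerate}
\item If $f'$ is universal and composable with $f$, then $f$ is universal if and
only if $f'f$ is.
\item If $\id$ is the identity over $S^1\times[0,1]$, then
$(f\otimes\id)_n=f_{n+1}$. Tensor products of universal maps are universal.
\item If $g_D$ and $f$ are universal, then the complex of all local maps over
$\Sigma$ is the free $K$-module of rank one generated by $f$.
\end{enumerate}
\end{lemm}
\begin{proof}
Up to the shift, $(f'f)_n$ is the composite of $f_n$ with
$\Hom_{U_{C'}}(V_\Sigma,f'_n)$. This gives (1). The first claim of (2) holds
because the bimodule of the cylinder is $U$. The second follows from it and from
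(1), since $f\otimes f'=(f\otimes\id)(\id\otimes f')$. The complex in (3) is
$$ \Hom_{U_C}\big(V_C,\Hom_{U_{C'}}(V_\Sigma,V_{C'})[2d\gamma(\Sigma)]\big). $$
The equivalence $f_0$ identifies it with $\End_{U_C}(V_C)$, taking $f$ to the
identity. Finally, the unit $K\to\End_{U_C}(V_C)$ is the map $(g_{D_C})_0$, which
is an equivalence by (2).
\end{proof}

\subsection{Factorizability}\label{factorizable-section}

An $E_2$-algebra $V$ has a horizontal and a vertical product, each of which is a
homomorphism for the other \cite[5.1.2]{L2}. We use the horizontal product to form
$V^e=V\otimes V^{op}$ and the Hochschild complex
$CH^\bullet(V,-)=\Hom_{V^e}(V,-)$. The threefold vertical product
$V\otimes V\otimes V\to V$ is a map of bimodules with respect to the middle factor.
By adjunction it gives maps,
$$ \theta_n:V\otimes V\otimes V^{\otimes n}\to
CH^\bullet\big(V,V\otimes V^{\otimes n}\big). $$

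\begin{defn}\label{factorizable}
An $E_2$-algebra $V$ is \emph{factorizable} if $\theta_n$ is an equivalence for
all $n\geq0$.
\end{defn}

The case $n=0$ is the condition of \cite{BJSS}, and it implies the others when $V$
is dualizable. The definition makes no use of a framed structure. When there is
one, it has the following meaning. Let $Q:S^1\to S^1\sqcup S^1$ be the reversed
pair of pants.

\begin{lemm}\label{pants}
A framed $E_2$-algebra $V$ is factorizable if and only if $g_P$ is universal.
Moreover, for any framed $E_2$-algebra,
$$ \Hom_{U\otimes U}(V_Q,V\otimes V)\simeq CH^\bullet(V,V^e). $$
\end{lemm}
\begin{proof}
Draw $P$ as a disc with two holes, one above the other. Its interior is obtained
from a collar of the outer circle by attaching a horizontal band which passes
between the holes. By excision, $V_P\simeq U\otimes_{V^e}V$ as a left $U$-module.
The target of $(g_P)_n$ is thus $CH^\bullet(V,V\otimes V^{\otimes n})$. The map
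itself is adjoint to the one induced by the inclusion of the upper hole, the band,
and the lower hole into the disc. This is the threefold vertical product, so
$(g_P)_n=\theta_n$.

In the same way, the interior of $Q$ is obtained by joining collars of its two
outputs by a band, so that $V_Q\simeq(U\otimes U)\otimes_{V^e}V$. Each end of the
band acts on the factorization homology of one disc through an interval in its
boundary, and this module is free of rank one. Hence $V\otimes V$ restricts to the
free $V^e$-module of rank one.
\end{proof}

\begin{prop}\label{all-universal}
Let $V$ be factorizable, and let $c$ be a universal map over $A$. Then every local
map built from $g_D$, $g_P$, $c$ and identities by tensor products, permutations
and compositions is universal. In particular, every bordism in $\B$ carries a
universal map.
\end{prop}
\begin{proof}
By Lemmas \ref{formal} and \ref{pants}, it suffices to treat $g_D$. Since
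$g_P\circ(g_D\otimes\id)=\id$, the map $g_D\otimes\id$ is universal. Hence the right
side of
$$ (\id\otimes c)\circ g_D=(g_D\otimes\id\otimes\id)\circ c $$
is universal. So is $\id\otimes c$, and therefore so is $g_D$.
\end{proof}

It remains to find $c$. We call a complex over a field \emph{tame} if its homology
is finite dimensional in each degree, and is either bounded below or bounded above.
If $X$ and $Y$ are tame and bounded on the same side, then
$X\otimes Y\simeq(X^*\otimes Y^*)^*$, where $*$ is the linear dual.

\begin{prop}\label{copairing}
Let $K=\kk$ be a field. Suppose that $V$ is nonzero, tame and factorizable, and
that $CH^\bullet(V,V^e)\simeq V[-2d]$ as complexes. Then there is a universal map
over $A$.
\end{prop}
\begin{proof}
The dual $W=V^*$ is a right $U$-module. Put
$T=(W\otimes W)\otimes_{U\otimes U}V_A$. By tameness,
$$ X_n:=\Hom_{U\otimes U}\big(V_A,V\otimes V\otimes V^{\otimes n}\big)
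\simeq(T\otimes W^{\otimes n})^*. $$
We have $Q=(P\sqcup\id)\circ(\id\sqcup A)$, and $g_P\otimes\id$ is universal.
Therefore,
$$ \Hom_{U\otimes U}(V_Q,V\otimes V)\simeq
\Hom_{U^{\otimes3}}\big(U\otimes V_A,V^{\otimes3}\big)\simeq X_1. $$
By Lemma \ref{pants} and the hypothesis, $(T\otimes W)^*\simeq V[-2d]$, and so
$T\otimes W\simeq W[2d]$. As $W$ is nonzero and tame, $T$ is tame and bounded on
the same side. Cancelling the Poincar\'e series of $W$, we find $T\simeq\kk[2d]$.
Such an equivalence is an element $c$ of $X_0[2d]$, that is, a local map over $A$.
Its adjoint $c_n$ is the equivalence $V^{\otimes n}\to(W^{\otimes n})^*$.
\end{proof}

\subsection{Hochschild complexes}\label{hochschild-section}

Let $R$ be an associative algebra, let $E=R\otimes R^{op}$, and let $\Delta$ denote
$R$ regarded as a left $E$-module. The Hochschild complex
$V=CH^\bullet(R,R)=\End_E(\Delta)$ is the algebra of endomorphisms of the unit in
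the monoidal category of $R$-bimodules. This is its $E_2$-structure: the horizontal
product is composition, and the vertical one is $\otimes_R$. We write
$\langle\Delta\rangle$ for the smallest full subcategory of $E$-modules which
contains $\Delta$ and is closed under shifts and colimits. It is closed under
retracts.

\begin{prop}\label{criterion}
Suppose that $\Delta$ is a perfect $E$-module, and that one of the following holds.
\begin{enumerate}
\item[(a)] $E\in\langle\Delta\rangle$.
\item[(b)] $K=\kk$ is a field, $R$ is tame, and $E^*\in\langle\Delta\rangle$.
\end{enumerate}
Then $V$ is factorizable, and in case {\rm(b)} it is tame. If in addition
$\Hom_E(\Delta,E)\simeq\Delta[-d]$ as $R$-bimodules, then
$CH^\bullet(V,V^e)\simeq V[-2d]$.
\end{prop}

The proof is a double centralizer argument, as in \cite{Ke} and \cite{DGI}.

\begin{proof}
Put $\Delta^\vee=\Hom_E(\Delta,E)$. Since $\Delta$ is perfect, the complex $V$ is
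obtained from $R$ by finitely many shifts, cones and retracts. In case (b) it is
therefore tame, and bounded on the same side as $R$.

An $E$-bimodule $F$ defines a functor $F(X)=F\otimes_EX$ on left $E$-modules, and
$CH^\bullet(E,F)$ is the complex of natural transformations $\id\to F$. Restricting
these to the full subcategory on $\Delta$ gives a map,
$$ r_F:CH^\bullet(E,F)\to CH^\bullet\big(V,\Hom_E(\Delta,F(\Delta))\big). $$
By adjunction the target is $\Hom_{E^e}(\Delta^\vee\otimes_V\Delta,F)$, and $r_F$ is
composition with the evaluation $\Delta^\vee\otimes_V\Delta\to E$. Let $N$ be the
cone of the evaluation. Then $N(X)$ is the cone of
$\Hom_E(\Delta,X)\otimes_V\Delta\to X$. It vanishes for $X=\Delta$, hence for all
$X\in\langle\Delta\rangle$.

In case (a) we get $N=0$, and $r_F$ is always an equivalence. In case (b), let $Y$
be tame and bounded on the same side as $R$. Then,
$$ \Hom_{E^{op}}(N,E\otimes Y)\simeq\big(N(E^*)\otimes Y^*\big)^*=0. $$
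Since $\Hom_{E^e}(N,F)\simeq CH^\bullet(E,\Hom_{E^{op}}(N,F))$, the map $r_F$ is an
equivalence whenever $F$, as a right module, is the tensor product of a perfect
module with such a $Y$. In both cases, then, $r_F$ is an equivalence for
$F=E\otimes V^{\otimes n}$ and for $F=\Delta\otimes\Delta^\vee$.

As a bimodule over itself, $E$ is the external tensor product of the perfect
bimodules $R$ and $R^{op}$. The K\"unneth map
$$ V\otimes V\otimes V^{\otimes n}\to CH^\bullet(E,E\otimes V^{\otimes n}) $$
is thus an equivalence. Here the first two factors act on an $R$-bimodule
$X=\Delta\otimes_RX\otimes_R\Delta$ through the two copies of $\Delta$. Restricting
to $X=\Delta$ gives $\theta_n$. So $V$ is factorizable.

Under the last hypothesis, the same decomposition gives
$\Hom_{E^e}(E,E^e)\simeq E[-2d]$. For $F=\Delta\otimes\Delta^\vee$ we have
$\Hom_E(\Delta,F(\Delta))\simeq V^e$, and therefore,
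$$ CH^\bullet(V,V^e)\simeq CH^\bullet(E,F)\simeq(E\otimes_{E^e}F)[-2d]
\simeq(\Delta^\vee\otimes_E\Delta)[-2d]\simeq V[-2d]. $$
This proves the last claim.
\end{proof}

\section{$\E_V$ and string operations}\label{action-section}

We now organize the local maps into a symmetric monoidal category $\E_V$ over $\B$,
and show that field theories on $V$ are sections of it. We obtain $\E_V$ from a
universal property, so that no coherences have to be written down.

\subsection{Bordisms with discs}\label{disc-section}

For a closed $1$-manifold $C$, a finite union of discs $X$, and $m\in\ZZ$, let
$(C,X,m)$ denote the morphism,
$$ (C\times[0,1])\sqcup X:\ (C,m)\to(C\sqcup\partial X,m), $$
of $\B_\ZZ$. Let $\J$ be the full subcategory on these objects of the category of
arrows of $\B_\ZZ$. It is symmetric monoidal, and source and target give symmetric
monoidal functors,
$$ \sigma:\J\to\B,\qquad \tau:\J\to\B_\ZZ, $$
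where $\sigma$ forgets $m$. Consider the morphisms $(C,X,m)\to(C',X',m')$ which
$\sigma$ takes to $\Sigma$. There are none unless $m'=m+\gamma(\Sigma)$. In that
case they form the homotopy fibre, over $\Sigma\sqcup X'$, of the map of moduli
spaces which glues in $X$. By isotopy extension this fibre is
\begin{equation}\label{embeddings}
\Emb(X,\Sigma\sqcup X'),
\end{equation}
and composition is composition of embeddings. In particular, the fibre of $\sigma$
over $\emptyset$ is $\D_\ZZ$, and $\tau$ restricts to its inclusion into $\B_\ZZ$.

The category $\Cat_{/\B}$ of categories over $\B$ is symmetric monoidal, with product
$\KK\times\KK'\to\B\times\B\to\B$. Since $\sigma$ is symmetric monoidal, the functor
$$ L(\KK)=\KK\times_\B\J $$
is lax symmetric monoidal. It takes the unit to $\D_\ZZ$, so it lifts to a lax
symmetric monoidal functor with values in $\D_\ZZ$-module categories, equipped with
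the relative tensor product.

\begin{prop}\label{flat}
The functor $L:\Cat_{/\B}\to\Mod_{\D_\ZZ}(\Cat)$ preserves colimits and is symmetric
monoidal.
\end{prop}
\begin{proof}
Colimits of module categories are computed in $\Cat$. We use the criterion for
exponentiability from \cite{AF2}; see also \cite[B.3]{L2}. It says that pullback
along $\sigma$ preserves colimits, provided that for all $\Sigma:C\to C'$ and
$\Sigma':C'\to C''$, and all objects $x$ over $C$ and $z$ over $C''$, composition
induces an equivalence,
\begin{equation}\label{coend}
\Map_{\Sigma'}(-,z)\otimes_{\J_{C'}}\Map_\Sigma(x,-)\to\Map_{\Sigma'\circ\Sigma}(x,z).
\end{equation}
The left side is the coend over the fibre $\J_{C'}$, and the subscripts indicate
morphisms over the given bordism. The integers $m$ play no role here, and we omit
them.

Let $x=(C,X)$ and $z=(C'',X'')$, and put $Y=(\Sigma'\setminus C'')\sqcup X''$. Let
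$\mathcal O$ be the poset of open subsets of $Y$ which are disjoint unions of a collar
of $C'$ and finitely many open discs. The space of collars is contractible, so by
\eqref{embeddings} each $O\in\mathcal O$ defines, functorially, an object $y_O$ of
$\J_{C'}$ with a morphism to $z$ over $\Sigma'$. The sets $O$ containing a given
finite subset of $Y$ form a cofiltered poset, which is contractible. The
Seifert--van Kampen theorem \cite[A.3.1]{L2}, applied to framed configuration spaces,
now gives
$$ \colim_{O}\Emb(X',O)\simeq\Emb(X',Y),\qquad
\colim_{O}\Emb(X,\Sigma\cup O)\simeq\Emb(X,\Sigma\cup Y), $$
for every union of discs $X'$. The first formula says that the presheaf
$\Map_{\Sigma'}(-,z)$ is the colimit of the presheaves represented by the $y_O$. The
coend in \eqref{coend} is thus $\colim_O\Map_\Sigma(x,y_O)$, and the second formula
says that \eqref{coend} is an equivalence.

For the second claim, write $N_n$ for the space of chains of $n$ composable
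morphisms. A point of $N_nL(\KK)$ consists of a point of $N_n\KK$, lying over bordisms
$\Sigma_1,\dots,\Sigma_n$, an initial integer $m_0$, unions of discs
$X_0,\dots,X_n$, and embeddings $X_{j-1}\to\Sigma_j\sqcup X_j$. Let $N^0_n(\KK)$ be
the subspace where $m_0=0$ and $X_n=\emptyset$. If we follow a disc along the chain,
it either falls into some $\Sigma_j$ or arrives in $X_n$. Separating the two kinds of
discs shows that the action map,
$$ N^0_n(\KK)\times N_n\D_\ZZ\to N_nL(\KK), $$
is an equivalence. A disc which falls into $\Sigma_j\sqcup\Sigma'_j$ falls into
exactly one of the two, so we also have
$N^0_n(\KK)\times N^0_n(\KK')\simeq N^0_n(\KK\times\KK')$. Together these give,
$$ N_nL(\KK)\otimes_{N_n\D_\ZZ}N_nL(\KK')\simeq N_nL(\KK\times\KK'). $$
So the bar construction of $L(\KK)$ and $L(\KK')$ over $\D_\ZZ$ has colimit
$L(\KK\times\KK')$ in simplicial spaces. The nerve is fully faithful, so the same is
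true in $\Cat$.
\end{proof}

\subsection{The category $\E_V$ of local maps}\label{EV-section}

We enlarge the universe so that $\C$ is an object of $\Cat$. The functor \eqref{V-d}
makes it a commutative algebra in $\Mod_{\D_\ZZ}(\Cat)$. By Proposition \ref{flat} and
the adjoint functor theorem, $L$ has a right adjoint, and this is lax symmetric
monoidal.

\begin{defn}\label{EV}
$\E_V\to\B$ is the value on $\C$ of the right adjoint of $L$.
\end{defn}

Thus $\E_V$ is a symmetric monoidal category over $\B$. Functors $\KK\to\E_V$ over $\B$
are the same as $\D_\ZZ$-linear functors $L(\KK)\to\C$. If $\KK\to\B$ is symmetric
monoidal, then,
\begin{equation}\label{adjunction}
\Map^\otimes_{/\B}(\KK,\E_V)\simeq\Map^\otimes_{\D_\ZZ/}\big(L(\KK),\C\big).
\end{equation}

\begin{prop}\label{description}
The objects of $\E_V$ over $C$ are the left $U_C$-modules, and the morphisms over
$\Sigma$ are the local maps. Composition and tensor product are those of local maps.
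\end{prop}
\begin{proof}
Let $\KK=[n]\to\B$ be a chain $C_0\to\cdots\to C_n$, with composites
$\Sigma_{ij}:C_i\to C_j$ for $i\leq j$, and put $m_j=\gamma(\Sigma_{0j})$. Then
$L([n])=\J'\times\ZZ$, where $\J'$ consists of the objects $(C_j,X,m_j)$. A
$\D_\ZZ$-linear functor $L([n])\to\C$ is a $\D$-linear functor $\J'\to\C$. This in turn
is a colimit preserving $\C$-linear functor $\mathcal P\to\C$, where
$$ \mathcal P=\Psh(\J')\otimes_{\Psh(\D)}\C. $$

The objects $e_j=(C_j,\emptyset,m_j)$ generate $\J'$ under the action of $\D$, so they
generate $\mathcal P$ under shifts and colimits. The functor $\Psh(\D)\to\Psh(\J')$
given by acting on $e_i$ has the right adjoint $G\mapsto G(-\otimes e_i)$, which
preserves colimits. By \eqref{embeddings}, this adjoint takes $X\otimes e_j$ to
$\Emb(-,\Sigma_{ij}\sqcup X)$ if $i\leq j$, and to the empty presheaf otherwise. The
former is the Day convolution of $\Emb(-,\Sigma_{ij})$ and $\Emb(-,X)$. The right
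adjoint is therefore $\Psh(\D)$-linear, and the adjunction survives the base change
to $\C$.

It follows that the $e_j$ are compact generators of $\mathcal P$, that
$\Hom(e_i,e_j)$ is $V_{\Sigma_{ij}}$ for $i\leq j$ and zero otherwise, and that
composition is given by gluing. By Morita theory \cite[4.8.5]{L2}, $\mathcal P$ is the
category of right modules over the triangular algebra $\End(\bigoplus e_j)$, and the
functors $F:\mathcal P\to\C$ in question are its left modules. Such a module consists of
$U_{C_j}$-modules $F(e_j)[-2dm_j]$, with local maps over the $\Sigma_{ij}$ that are
compatible with composition. The cases $n=0,1,2$ give the objects, morphisms and
composition. The tensor product of $F$ and $F'$ is the functor they induce on
$L(\KK)\otimes_{\D_\ZZ}L(\KK')\simeq L(\KK\times\KK')$. It has the value
$F(e_i)\otimes F'(e'_j)$ on the generator $e_i\otimes e'_j$, with the action of
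$V_{\Sigma\sqcup\Sigma'}\simeq V_\Sigma\otimes V_{\Sigma'}$ on the two factors.
\end{proof}

A symmetric monoidal section of $\E_V\to\B$ assigns a $U$-module $N$ to the circle, and
a $U$-linear map $V\to N$ to the disc $D$. We call the section \emph{normalized} if this
map is an equivalence.

\begin{prop}\label{sections}
The space $\T_d(V)$ is equivalent to the space of normalized symmetric monoidal
sections of $\E_V\to\B$. Such a section takes $C$ to $V_C$, and takes each $\Sigma$ in
$\D$ to $g_\Sigma$.
\end{prop}
\begin{proof}
By \eqref{adjunction}, the sections are the symmetric monoidal functors $F:\J\to\C$ under
$\D_\ZZ$. The functor $\tau$ has a fully faithful right adjoint, which takes an object to
its identity arrow. So $\tau$ is a symmetric monoidal localization. Composition with
$\tau$ therefore identifies symmetric monoidal functors on $\B_\ZZ$ with those on $\J$
which invert the units of the adjunction,
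$$ (C,X,m)\to(C\sqcup\partial X,\emptyset,m). $$
Each unit is a tensor product of an identity and copies of the morphism
$\eta:(\emptyset,D,0)\to(S^1,\emptyset,0)$. The morphism $\eta$ lies over $D$ and is given
by the identity embedding, so $F(\eta)$ is the map $V\to N$. This proves the first claim.

For a normalized section, the local map over $D_C$ identifies the object over $C$ with
$V_C$. The last claim follows by applying the section to $\Sigma\circ D_C=D_{C'}$.
\end{proof}

We write $Z_\Sigma$ for the local map over $\Sigma$ of a theory $Z$. It encodes the
operations of $Z$ for all surfaces obtained from $\Sigma$ by cutting out further inputs.

\subsection{Classification of field theories}\label{classification-section}

\begin{thrm}\label{main}
Let $V$ be a factorizable framed $E_2$-algebra over $K$, and let $Z\in\T_d(V)$ be a theory
for which $Z_A$ is universal. Then the map,
$$ \T_0(K)\to\T_d(V),\qquad I\mapsto I\otimes Z, $$
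is a homotopy equivalence.
\end{thrm}
\begin{proof}
By Propositions \ref{all-universal} and \ref{sections}, all $Z_\Sigma$ are universal. We
use nothing else.

Let $\E_K$ be the category of Definition \ref{EV} for the algebra $K$ and dimension $0$.
All factorization homology of $K$ is $K$, so $\E_K\simeq\B\times\C$. For any symmetric
monoidal $\KK\to\B$, we may tensor a functor $L(\KK)\to\C$ with the composite of
$L(\KK)\to\J$ and $Z\tau$. By \eqref{adjunction} and the Yoneda lemma, this defines a
symmetric monoidal functor over $\B$,
$$ \Psi:\E_K\to\E_V. $$
It takes a complex $Y$ over $C$ to $Y\otimes V_C$, and a map $a:Y\to Y'$ over $\Sigma$ to
$a\otimes Z_\Sigma$. On sections it induces $I\mapsto I\otimes Z$.

Let $\E^0_K$ and $\E^0_V$ be the full subcategories on the objects equivalent to $K$ and to
$V_C$, respectively, over each $C$. They are closed under tensor products, and $\Psi$
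restricts to an essentially surjective functor $\E^0_K\to\E^0_V$. By Lemma
\ref{formal}(3), it is an equivalence on the spaces of morphisms over every $\Sigma$. It is
therefore an equivalence of symmetric monoidal categories over $\B$, and induces an
equivalence between their spaces of symmetric monoidal sections.

Normalized sections take values in these subcategories. It remains to see that a section
of $\E^0_K$ is normalized if and only if its image is. Let $a\in H_0(K)$ be its value on
$D$. The value of the image is $a\cdot\id_V$. Since $g_D$ is universal, $K\to\End_U(V)$ is
an equivalence of algebras, so one is invertible exactly when the other is.
\end{proof}

\subsection{Existence}\label{existence-section}

Over a field, a theory $Z$ as in Theorem \ref{main} can be constructed from $V$ alone. We
need one fact about $\B$. By the main theorem and Theorem 6.1 of \cite{GMTW}, its
classifying space is $|\B|\simeq\Omega^{\infty-1}MTSO(2)$. This space is connected, with
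$\pi_1=\ZZ$ and $\pi_2=0$.

\begin{thrm}\label{line}
Let $V$ be a nonzero, tame and factorizable framed $E_2$-algebra over a field $\kk$, with
$CH^\bullet(V,V^e)\simeq V[-2d]$. Then there is a theory $Z\in\T_d(V)$ all of whose local
maps are universal, and
$$ \kk\to\T_d(V),\qquad\lambda\mapsto\lambda^\gamma Z, $$
is a homotopy equivalence, where $\kk$ is a discrete set.
\end{thrm}
\begin{proof}
By Propositions \ref{copairing} and \ref{all-universal} and Lemma \ref{formal}(3), the
space of local maps over any bordism is a discrete one-dimensional vector space. Its
nonzero elements are the universal maps. These are closed under composition and tensor
product, so they form a symmetric monoidal subcategory $\E^\times\subset\E^0_V$.

Composition with a morphism of $\E^\times$ is a map of $\kk^\times$-torsors, hence a
bijection. So $\E^\times\to\B$ is a left fibration, and it is classified by a lax symmetric
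monoidal functor $\varphi$ from $\B$ to spaces. The value $\varphi(\emptyset)$ is the group
$B\kk^\times$ of lines. Each $\varphi(C)$ is a torsor over it, because
$\End_{U_C}(V_C)\simeq\kk$. Maps of torsors are equivalences, so $\varphi$ is a symmetric
monoidal functor from $\B$ to the groupoid of $B\kk^\times$-torsors. In other words, it is an
infinite loop map,
$$ |\B|\to B^2\kk^\times, $$
and a null homotopy of this infinite loop map is a symmetric monoidal section of
$\E^\times$.

Let $S$ be the connective spectrum of $|\B|$. Its homotopy groups in degrees $0,1,2$ are
$0,\ZZ,0$. By the Hurewicz theorem, $H_1(S)=\ZZ$ and $H_2(S)=0$. Thus
$H^2(S;\kk^\times)=0$, and a section exists. Its value on $D$ is a nonzero element of
$\End_U(V)\simeq\kk$, so it is normalized. This is the theory $Z$. The second claim follows
from Theorem \ref{main} and Proposition \ref{scalars}.
\end{proof}

\section{Variations and applications}\label{variations-section}

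We apply the classification to three families of algebras. In each case the work is to
check one of the two conditions of Proposition \ref{criterion}.

\subsection{Closed surfaces and isolated singularities}\label{MF-section}

Let $\overline\B$ be the category of all oriented bordisms, with no condition on the
outputs. Sections \ref{local-section}, \ref{disc-section} and \ref{EV-section} did not use
that condition, and they hold verbatim for $\overline\B$, with the same subcategory $\D$.
Let $\kk$ have characteristic zero, and take $K=\kk[t,t^{-1}]$ with $t$ of degree $2$, and
$d=0$. We write $\kappa_j$ for the Miller--Morita--Mumford classes.

\begin{thrm}\label{closed}
Let $Z:\overline\B\to\C$ be a symmetric monoidal functor whose framed $E_2$-algebra $V$ is
nonzero and factorizable. Then every extension of $V$ to $\overline\B$ is equivalent, as an
extension, to
$$ \lambda^\gamma\exp\Big(\sum_{j\geq1}s_jt^j\kappa_j\Big)\cdot Z, $$
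for unique $\lambda\in\kk^\times$ and $s_1,s_2,\ldots\in\kk$.
\end{thrm}
\begin{proof}
There is one more elementary bordism, the cap $D':S^1\to\emptyset$. The annulus
$A'=D'\circ P$ satisfies $(A'\sqcup\id)\circ(\id\sqcup A)=\id$. So $V$ is dualizable, and
$Z(A')$ is a perfect pairing. Cutting a disc out of $D'$ leaves $A'$. Hence $(Z_{D'})_n$ is
the equivalence $V\otimes V^{\otimes n}\to\Hom(V,V^{\otimes n})$ given by this pairing, and
$Z_{D'}$ is universal. By Lemmas \ref{formal} and \ref{pants}, so are $Z_{A'}$ and then
$\id\otimes Z_A$. This says that $(Z_A)_n$ is an equivalence for $n\geq1$. As $V$ is a
nonzero finite sum of shifts of $K$, the case $n=0$ follows. With Proposition
\ref{all-universal}, we see that all local maps of $Z$ are universal.

The proof of Theorem \ref{main} now identifies the extensions of $V$ with those of $K$. An
extension of $K$ sends the four elementary bordisms to invertible scalars, and $|\D|$ is
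contractible since $\D$ has an initial object. The extensions of $K$ are thus the infinite
loop maps from $|\overline\B|\simeq\Omega^{\infty-1}MTSO(2)$ to $BGL_1(K)$; see \cite{GMTW}.
The spectrum of units of $K$ has $\pi_0=\kk^\times$, and its other nonzero homotopy groups
are $\pi_{2j}=\kk$. These are rational, so it is a product of Eilenberg--Mac Lane spectra.
Finally, $\gamma$ identifies $\pi_0MTSO(2)$ with $\ZZ$, and the $\kappa_j$ form a basis of
the rational cohomology of $MTSO(2)$ in positive degrees. This gives the stated parameters,
as in the rank one case of \cite{Te}.
\end{proof}

Let $w\in\kk[[x_1,\dots,x_n]]$ have an isolated singularity at the origin, and let $MF(w)$
be its $K$-linear category of matrix factorizations.

\begin{coro}\label{MF-corollary}
Theorem \ref{closed} applies to every theory whose underlying $E_2$-algebra is the
Hochschild cochain complex of $MF(w)$.
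\end{coro}
\begin{proof}
By Dyckerhoff \cite{Dy}, the stabilized residue field is a compact generator of the matrix
factorizations of an isolated singularity. Let $R$ be its endomorphism algebra for $w$. He
also shows that $R$-bimodules are the factorizations of $w(x)-w(y)$, and that $\Delta$ is
the stabilized diagonal, which is compact. The Koszul complex of $x_1,\dots,x_n$ on the
diagonal resolves the residue field. So $\langle\Delta\rangle$ contains a generator, and
Proposition \ref{criterion}(a) applies.
\end{proof}

The homology of this algebra is the Jacobian ring of $w$, which is semisimple only when $w$
is a nondegenerate quadratic singularity.

\subsection{Classifying spaces}\label{BG-section}

From now on, $K=\kk$ is any field. Let $G$ be a compact Lie group. We assume that $G$ is
connected, or that $\kk$ has characteristic $p$ and $\pi_0G$ is a $p$-group.

\begin{thrm}\label{BG-theorem}
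Let $V$ be a framed $E_2$-algebra whose underlying $E_2$-algebra is the Hochschild cochain
complex of $R=C^\bullet(BG;\kk)$, and let $d=-\dim G$. Then the conclusions of Theorem
\ref{line} hold for $V$.
\end{thrm}
\begin{proof}
The algebra $R$ is tame, and $E$ is the $E_\infty$-algebra of cochains on $X=BG\times BG$.
Consider the local systems of complexes on $X$ obtained from the constant system by
finitely many shifts, cones and retracts. Taking cochains is a symmetric monoidal
equivalence from these to perfect $E$-modules. It takes the fibre at a point to
$-\otimes_E\kk$. By the assumption on $\pi_0G$, every local system with finite dimensional
total homology is of this kind.

The diagonal $BG\to X$ is equivalent to a bundle with fibre $G$, and $\Delta$ corresponds to
its system of fibrewise cochains. So $\Delta$ is perfect, and
$\Delta\otimes_E\kk\simeq C^\bullet(G)$. The bundle is orientable over $\kk$, again by the
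assumption on $\pi_0G$. Fibrewise Poincar\'e duality gives
$\Hom_E(\Delta,E)\simeq\Delta[\dim G]$.

As $E$ is commutative and $\kk\in\langle E\rangle$, the module $\Delta\otimes_E\kk$ lies in
$\langle\Delta\rangle$. It is a nonzero sum of shifts of $\kk$, so
$\kk\in\langle\Delta\rangle$. The module $E^*=C_\bullet(X)$ is a colimit over $X$ of copies
of $\kk$, so it lies in $\langle\Delta\rangle$ too. Now apply Proposition \ref{criterion}(b)
and Theorem \ref{line}.
\end{proof}

Here $V\simeq C^\bullet(LBG)[\dim G]$ is the complex on whose cohomology the operations of
\cite{CM} act. For a finite $p$-group, its cohomology is the Hochschild cohomology of the
symmetric Frobenius algebra $\kk[G]$.

\subsection{Free loop spaces of manifolds}\label{manifold-section}

Let $M$ be a closed simply connected manifold of dimension $d$, and let
$R=C_\bullet(\Omega M;\kk)$. This algebra is tame. Its bimodules are the local systems of
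complexes on $M\times M$, and $\Delta$ is the system of fibrewise chains of the diagonal. By
\cite{BD}, $\Delta$ is perfect and $\Hom_E(\Delta,E)\simeq\Delta[-d]$. Consequently,
$$ CH^\bullet(R,R)\simeq C_\bullet(LM;\kk)[-d], $$
and an orientation of $M$ refines this $E_2$-algebra to a framed one \cite{BR}.

We say that $M$ is \emph{elliptic over $\kk$} if $\sum_{i\leq n}\dim H_i(\Omega M;\kk)$ is
bounded by a polynomial in $n$. We use the structure theorem of F\'elix, Halperin and Thomas
\cite{FHT}, in the form recalled in \cite[section 4]{JM}. For elliptic $M$, it says that
$\pi_\bullet(M)\otimes\mathbb Q$ is finite dimensional if $\kk$ has characteristic zero, and
that in positive characteristic $H_\bullet(\Omega M;\kk)$ is a finite module over a finitely
generated central polynomial subalgebra.

\begin{thrm}\label{manifold-theorem}
Let $M$ be elliptic over $\kk$, and let $V$ be any framed $E_2$-algebra whose underlying
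$E_2$-algebra is $CH^\bullet(R,R)$. Then there is a field theory $Z$ of dimension $d$ on $V$
such that $\lambda\mapsto\lambda^\gamma Z$ is a homotopy equivalence from the discrete set
$\kk$ to $\T_d(V)$.
\end{thrm}
\begin{proof}
By Proposition \ref{criterion}(b) and Theorem \ref{line}, it suffices to show that
$E^*\in\langle\Delta\rangle$. We first find a nonzero $N\in\langle\Delta\rangle$ whose total
homology is finite dimensional.

In characteristic zero, we may replace $M$ by its rationalization, since this does not
change $R$. It has a finite Postnikov tower $M=M_r\to\cdots\to M_0=*$, in which
$M_j\to M_{j-1}$ is a principal fibration with connected fibre $F_j$. Put
$X_j=M\times_{M_j}M$, and let $\Delta_j$ be the system of fibrewise chains of
$X_j\to M\times M$. Then $\Delta_r=\Delta$, and $\Delta_0$ is the constant system $\kk$. The
space $X_j$ is the homotopy fibre of
$$ X_{j-1}\to M_j\times_{M_{j-1}}M_j\simeq M_j\times F_j\to F_j. $$
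So, as a space over $M\times M$, $X_{j-1}$ is a colimit over $F_j$ of spaces equivalent to
$X_j$. It follows that $\Delta_{j-1}\in\langle\Delta_j\rangle$, and we may take $N=\kk$.

In characteristic $p$, we follow Jones and McCleary \cite{JM} in lifting central elements.
The algebra $V$ consists of the endomorphisms of the identity functor of local systems on
$M$. It is thus the limit over $x\in M$ of the algebras $C_\bullet(\Omega_xM)$. This gives
the multiplicative spectral sequence of \cite{CJY},
$$ H^{-\bullet}(M;\kk)\otimes H_\bullet(\Omega M;\kk)\Longrightarrow H_\bullet(V), $$
which has finitely many columns. Let $h:H_\bullet(V)\to H_\bullet(R)$ be its edge map. If an
element of even degree is central on one page, then its $p$-th power is a cycle, and is
central on the next page. Hence every homogeneous central element of $H_\bullet(R)$ has a
power in the image of $h$. We can therefore choose $z_1,\dots,z_r\in H_\bullet(V)$ of positive
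degree, such that the $h(z_i)$ are central and $H_\bullet(R)$ is a finite module over the
algebra they generate.

Each $z_i$ acts naturally on all $R$-bimodules from the left, and it induces multiplication
by $h(z_i)$ on homology. Put $N_0=\Delta$, and let $N_i$ be the cone of $z_i$ on $N_{i-1}$. By
induction, $H_\bullet(N_i)$ is a finite module over $\kk[h(z_1),\dots,h(z_r)]$, on which the
first $i$ generators act nilpotently. Thus $N=N_r$ has finite dimensional homology. It is
nonzero, because $H_0(N)=\kk$.

We finish in the same way in both cases. Let $x:*\to M\times M$ be the base point. As a local
system, $E^*$ is the coinduced system $x_*\kk$. It is bounded above, so it is the colimit of
its truncations to degrees $\geq-n$. These are finite extensions of shifts of the constant
system, since $M\times M$ is simply connected. Hence $E^*\in\langle\kk\rangle$, and the
fibrewise tensor product $N\otimes E^*$ lies in $\langle N\rangle\subset\langle\Delta\rangle$.
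As $N$ is fibrewise dualizable, the projection formula gives
$N\otimes x_*\kk\simeq x_*x^*N$. This is a nonzero sum of shifts of $E^*$, so
$E^*\in\langle\Delta\rangle$.
\end{proof}

In the theory with $\lambda=0$, all operations with $\gamma>0$ vanish. We call the other
theories \emph{nonzero}. A theory is therefore nonzero as soon as a single one of these
operations is. The theorem reduces comparisons in string topology to genus zero.

\begin{coro}\label{comparison}
Let $M$ be elliptic over $\kk$, and let $Z$ and $Z'$ be nonzero theories of dimension $d$
whose underlying $E_2$-algebras are equivalent to $CH^\bullet(R,R)$. Then every equivalence
between their framed $E_2$-algebras extends to an equivalence $Z'\simeq\lambda^\gamma Z$ in all
genera. The scalar $\lambda\in\kk^\times$ is unique, and the space of such extensions is
contractible.
\end{coro}

The loop coproduct of string topology takes the unit to $\chi(M)$ times the class of a pair
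of constant loops \cite{Ta}, and passing from $Z$ to $\lambda^\gamma Z$ multiplies the
coproduct by $\lambda$. This fixes the scalar when the Euler characteristic is nonzero.

\begin{coro}\label{euler-corollary}
In the situation of Theorem \ref{manifold-theorem}, suppose that $\chi(M)\neq0$ in $\kk$. Then
any two theories in $\T_d(V)$ which induce the loop coproduct on homology are equivalent, by a
contractible space of equivalences.
\end{coro}

Ellipticity entered only through the finite dimensional module $N$. For other manifolds we do
not expect $V$ to be factorizable, and we do not know whether its extensions are unique.
Proposition \ref{sections} holds for every framed $E_2$-algebra, so this has become a question
about the complexes of local maps. It would be interesting to compute them for a connected sum
of products of spheres.

\end{document}
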